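# Stratifiable spaces, $M_1$-spaces, and the function space $C_k(\omega^\omega)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a zero-dimensional stratifiable space with a countable network in which no point has a $\sigma$-closure-preserving local $\pi$-base. This is a strong negative answer to Ceder's $M_3\Rightarrow M_1$ problem. In the opposite direction, we prove that the product of any stratifiable space with $\mathbb Q$, or with the function space over the metric fan, is $M_1$. It follows that $C_k(Z)$ is $M_1$ for every Polish space $Z$, which settles the Gartside–Reznichenko problem on $C_k(\omega^\omega)$. We also prove that $C_k(\omega^\omega)$ is not a $\mu$-space.

## 1. Introduction

Spaces are regular and $T_1$. A family $\mathcal B$ is *closure-preserving* (CP) if $\overline{\bigcup\mathcal B'}=\bigcup_{B\in\mathcal B'}\overline B$ for every $\mathcal B'\subseteq\mathcal B$. A space is $M_1$ if it has a $\sigma$-CP base. It is *stratifiable*, or $M_3$, if one can assign to each closed set $H$ open sets $G_n(H)\supseteq H$, monotone in $H$, such that $H=\bigcap_n\overline{G_n(H)}$.

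A *local $\pi$-base* at a point is a family of nonempty open sets such that each neighborhood of the point contains one of them. A space is *$F_\sigma$-metrizable* if it is a countable union of closed metrizable subspaces. A *$\mu$-space* is a subspace of a countable product of paracompact $F_\sigma$-metrizable spaces. We write $C_k(Z)$ for the continuous real functions on $Z$ with the compact-open topology.

### Previous results

Ceder [2] proved in 1961 that $M_1$-spaces are $M_3$, and asked whether the converse holds. See [9] for a survey. Gruenhage [7] and Junnila [13] proved that every stratifiable space has a $\sigma$-CP *quasi-base*, that is, a family containing a base of not necessarily open neighborhoods at each point. A stratifiable space is known to be $M_1$ if it is first countable (Itō [12]), sequential (Mizokami and Shimane [17]), or a $\mu$-space (see [9]).

Gartside and Reznichenko [6] proved that $C_k(Z)$ is stratifiable for every Polish space $Z$. This made $C_k(\omega^\omega)$ the standard candidate for a counterexample, and raised the problems of whether it is $M_1$ and whether it is a $\mu$-space. The partial results were these.

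- Gruenhage and Tamano [10] proved that $C_k(Z)$ is a $\mu$-space, hence $M_1$, when $Z$ is $\sigma$-compact and Polish.
- Nyikos, and Gartside and Glyn, excluded $\sigma$-CP bases of a natural form in $C_k(\omega^\omega)$ (see [18]).
- Tamano and Todorčević [19] proved that the function space over $\omega^\omega$ with the *pointwise* topology is not a $\mu$-space.

A 2018 preprint of Chen and Wang [3] claims a stratifiable space that is not $M_1$. I have not verified its argument and do not use it. Leibo [15] still describes Ceder's problem as open in August 2026.

### New results

Let $M=(\omega\times\omega)\cup\{\infty\}$ be the *metric fan*. The points of $\omega\times\omega$ are isolated, and the sets $M_n=\{\infty\}\cup((\omega\setminus n)\times\omega)$ form a base at $\infty$.

**Theorem A.** There is a zero-dimensional stratifiable space $X$ with a countable network in which no point has a $\sigma$-CP local $\pi$-base. In particular, $X$ is not $M_1$.

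**Theorem B.** For every stratifiable space $S$, both $S\times\mathbb Q$ and $S\times C_k(M)$ are $M_1$.

**Theorem C.**

1. If $Z$ is metrizable and $C_k(Z)$ is stratifiable, then $C_k(Z)$ is $M_1$. In particular, $C_k(Z)$ is $M_1$ for every Polish space $Z$.
2. For Polish $Z$, the space $C_k(Z)$ is a $\mu$-space if and only if $Z$ is $\sigma$-compact.

Theorem A is stronger than the main theorem claimed in [3]. It excludes local $\pi$-bases at every point, and the example, being Lindelöf and zero-dimensional, has covering dimension zero. Theorem C(1) removes $\sigma$-compactness from the $M_1$ theorem of [10]. The "if" part of Theorem C(2) is from [10], and the converse is new. Theorems A and B together show that a factor of an $M_1$ product need not be $M_1$.

### The method

Our starting point is the analysis of functions on the metric fan by Gruenhage, Tsaban and Zdomskyy [11]. Bumps of a fixed height converge to zero when their supports escape every compact set. Yet continuity at $\infty$ confines each function to one of countably many closed layers. They use these facts to build iterated convergent sequences and to study sequentiality, and they pass to other domains by Dugundji extension.

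In Section 3 we use the same bumps, layers and extension operator to turn a quasi-base into a base. In Sections 2 and 4 we iterate the sequences of bumps infinitely often. One bump can then leave a prescribed member of a large family of sets while staying in many others. The limiting step is in the spirit of Erdős's argument [5]. The additional ingredient in Theorem A is a maximal topology in which this mechanism works for closures of open sets.

## 2. Proof of Theorem A

### 2.1. The underlying set

Let $\mathcal G$ be the countable set of locally constant functions $2^\omega\to\mathbb Q\cap[0,1)$. A *letter of level $j\in\omega$* is a triple $(j,g,K)$, where $g\in\mathcal G$ and $K\subseteq2^\omega$ is clopen.

We recursively define a countable tree $T$ of finite words, called *nodes*. Each node $t$ has a *floor* $f_t\in\mathcal G$ and continuous *ceilings* $h_{t,i}:2^\omega\to[0,1]$ for $i\in\omega$.

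The empty word is a node, with $f_\emptyset=0$ and $h_{\emptyset,i}=2^{-i}$. If $t$ is a node and $(j,g,K)$ is a letter with $f_t\le g\le h_{t,j}$, then $t'=t^\frown(j,g,K)$ is a node. We call it a *child of $t$ of level* $\ell(t')=j$, and put
$$
f_{t'}=g,\qquad 
h_{t',i}=\begin{cases}h_{t,i}&(i\le j),\\ \min(h_{t,j},\,g+2^{-i}1_K)&(i>j).\end{cases}
$$
By induction, $h_{t,0}=1$ and $f_t\le h_{t,i+1}\le h_{t,i}\le f_t+2^{-i}$.

Fix an uncountable set $\Lambda\subseteq2^\omega$ containing no copy of the Cantor set, for example a Bernstein set. A *branch* is an infinite word $a$ such that:

- all its finite initial segments $a|n$ are nodes;
- the levels of its letters tend to infinity;
- for each $x\in\Lambda$, the sequence $(f_{a|n}(x))_n$ is eventually constant.

Let $X$ be the set of all nodes and branches. Write $a\le b$ if $a$ is an initial segment of $b$. For $x\in\Lambda$, put
$$\varphi_x(a)=\max\{f_t(x):t\in T,\ t\le a\}\in\mathbb Q\cap[0,1).$$

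For a node $t$, let $N_j(t)$ be the set of $a\ge t$ whose letters after $t$ all have level at least $j$. The *cone* at $t$ is $C_t=N_0(t)$. If $u\in N_j(t)$ is a node, then
$$
N_j(u)\subseteq N_j(t),\qquad h_{u,j}=h_{t,j},\qquad f_t\le f_u\le h_{t,j}\le f_t+2^{-j}. \tag{1}
$$

### 2.2. A class of stratifiable topologies

In this section, a *monotone function* is an order-preserving function with values in $\mathbb Q\cap[0,1]$. For a nonempty node $w$ and a monotone function $\psi$ whose domain contains $C_w$, put
$$
L_w(\psi)=\sup\{2^k(\psi(a)-\psi(u)):\ k\ge\ell(w),\ u\in T\cap N_{\ell(w)}(w),\ a\in N_k(u)\}.
$$
This is a Lipschitz constant, and it has three immediate properties:

- $L_w(\psi)=0$ if $\psi$ is constant on $N_{\ell(w)}(w)$;
- $L_w(\max(\psi,\chi))\le\max(L_w(\psi),L_w(\chi))$;
- composing $\psi$ with a nondecreasing $c$-Lipschitz function multiplies $L_w$ by at most $c$.

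Fix a bijection $e:T\to\{1,2,\dots\}$. For $n\geq1$, let $\mathcal A_n$ be the set of monotone functions $\psi$ on $X$ such that $L_w(\psi)\le e(w)$ for all nonempty nodes $w$ with $e(w)\ge n$. Put $\mathcal A=\bigcup_n\mathcal A_n$.

By (1), $L_w(\varphi_x)\le1$. Also, $L_w(1_{C_s})=0$ unless $w<s$. Therefore
$$\Phi_0=\{\varphi_x:x\in\Lambda\}\cup\{1_{C_s}:s\in T\}\subseteq\mathcal A.$$
For $\Phi_0\subseteq\Phi\subseteq\mathcal A$, let $\tau_\Phi$ be the weakest topology making all members of $\Phi$ continuous.

**Lemma 2.1.** The space $(X,\tau_\Phi)$ is Hausdorff, zero-dimensional and stratifiable, and has a countable network. Each branch is the limit of its finite initial segments. The sets
$$
C_s\cap\bigcap_{i<m}\{\psi_i<r_i\}\qquad(s\in T,\ \psi_i\in\Phi,\ r_i\in\mathbb R) \tag{2}
$$
form a base.

*Proof.* Cones separate points, so $X$ embeds in $\mathbb Q^\Phi$. Thus it is Hausdorff and zero-dimensional.

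Let $a$ be a branch and $n\ge1$. Choose $m\geq1$ such that $e(a|i)\ge n$ for all $i\ge m$. Among these initial segments, choose one, $w$, of least level. Then $a\in N_{\ell(w)}(w)$. Choose $k\ge\ell(w)$ with $e(w)2^{-k}\le1/n$. Every sufficiently long node $p<a$ satisfies
$$
a\in N_k(p),\qquad 0\le\psi(b)-\psi(p)\le1/n\quad\text{for all }b\in N_k(p),\ \psi\in\mathcal A_n. \tag{3}
$$

It follows that $a|i\to a$. Hence, for $\psi\in\Phi$, each set $\{\psi>r\}$ is a union of cones, and the sets (2) form a base. It also follows from (3) that the sets $N_k(p)$ and the singletons of nodes form a countable network.

For a branch $a$, let $p_n(a)$ be a node $p$ as in (3). For a node $a$, let $p_n(a)=a$. Define open sets
$$
g_n(a)=C_{p_n(a)}\setminus\bigcup\{C_s:e(s)\le n,\ a\notin C_s\},\qquad G_n(H)=\bigcup_{a\in H}g_n(a).
$$
Then $G_n(H)$ contains $H$ and is monotone in $H$.

Suppose $H$ is closed and $y\notin H$. Take a neighborhood (2) of $y$ that misses $H$. Choose $n\ge e(s)$ such that $\psi_i\in\mathcal A_n$ and $\psi_i(y)<r_i-1/n$ for all $i<m$.

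Let $a\in H$. If $a\notin C_s$, then $g_n(a)$ misses $C_s$. Otherwise $\psi_i(a)\ge r_i$ for some $i$, and then $\psi_i\ge r_i-1/n$ on $g_n(a)$. So the neighborhood $C_s\cap\bigcap_i\{\psi_i<r_i-1/n\}$ of $y$ misses $G_n(H)$. ∎

A *basic neighborhood* of a node $u$ is a neighborhood of the form (2) with $s=u$. If it contains $a$, then it contains every node between $u$ and $a$.

### 2.3. A maximal topology

A *$j$-fan at a node $v$* is a sequence $(v_m)$ of distinct level-$j$ children of $v$ such that the sets $\{f_{v_m}\ne f_v\}$ are pairwise disjoint. Such fans always exist: take $v_m=v^\frown(j,f_v,K_m)$ with distinct $K_m$. We say that $v$ is *$j$-good for* a set $O\subseteq X$ if every $j$-fan at $v$ is eventually in $O$.

Consider the following two properties of $\tau_\Phi$. Each is required for every node $u$ and every neighborhood $O$ of $u$.

**(F)** For every $j$, some node of $N_j(u)$ is $j$-good for $O$.

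**(D)** For every $\varepsilon>0$, there is a continuous monotone function $\theta$ on $C_u$ such that $\theta(u)=0$, $\theta=1$ on $C_u\setminus O$, and $L_w(\theta)\le\varepsilon e(w)$ for all nodes $w>u$.

**Lemma 2.2.** Among the families $\Phi_0\subseteq\Phi\subseteq\mathcal A$ for which $\tau_\Phi$ satisfies (F) and (D), there is a maximal one.

*Proof.* In $\tau_{\Phi_0}$, every fan at $u$ converges to $u$. So (F) holds.

A $\tau_{\Phi_0}$-neighborhood of $u$ contains a set
$$\{a\in C_u:\varphi_x(a)-\varphi_x(u)<1/m\text{ for all }x\in F\}\setminus\bigcup_{s\in I}C_s,$$
where $F\subseteq\Lambda$ is finite and nonempty, and $I$ is a finite set of children of $u$. Enlarge $I$ so that its cones contain the finitely many nodes $w>u$ with $e(w)<m/\varepsilon$. Let $\theta=1$ on these cones, and elsewhere on $C_u$ let
$$\theta=\min\bigl(1,\ m\max_{x\in F}(\varphi_x-\varphi_x(u))\bigr).$$
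For $w>u$ in one of these cones, $L_w(\theta)=0$. For all other $w>u$, we have $L_w(\theta)\le m\le\varepsilon e(w)$. So (D) holds.

For the union of a chain of families, every neighborhood of $u$ contains a neighborhood defined by a single member of the chain. Thus (F) and (D) pass to unions of chains, and Zorn's lemma applies. ∎

Fix such a maximal $\Phi$, and give $X$ the topology $\tau=\tau_\Phi$. Maximality extends (F) from open sets to their closures.

**Lemma 2.3.** Let $U$ be open, let $t\in\overline U$ be a node, and let $j\in\omega$. Then some node of $N_j(t)$ is $j$-good for $\overline U$.

*Proof.* Put $N=N_j(t)$, and suppose no node of $N$ is $j$-good for $\overline U$. Then:

$(*)$ Every open set $O$ containing a node of $N$ contains a node of $N\setminus\overline U$.

Indeed, by (F) some node $v\in N$ is $j$-good for $O$. Since $v$ is not $j$-good for $\overline U$, one of its level-$j$ children lies in $O\setminus\overline U$.

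Branches are limits of their initial segments, so $(*)$ implies $U\cap N=\emptyset$. We shall construct a continuous function separating $t$ from $U$.

*Step 1: exits.* An *exit* is a node outside $N$ whose parent is in $N$. The cones at exits partition $C_t\setminus N$.

For $k\geq1$, a *$k$-separator* for an exit $w$ is a continuous monotone function $\theta$ on $C_w$ such that
$$\theta(w)=0,\qquad \theta=1\text{ on }U\cap C_w,\qquad L_z(\theta)\le e(z)/k\text{ for all nodes }z\ge w.$$
Let $E_k$ be the set of exits $w$ that have no $k$-separator or satisfy $e(w)\le k$. The sets $E_k$ increase with $k$ and cover the exits.

We claim that each node $u\in N\setminus\overline U$ has, for each $k$, a neighborhood missing $E_k$. Apply (D) to $u$, $X\setminus\overline U$ and $\varepsilon=1/(2k)$, obtaining $\theta$. If $w>u$ is an exit with $\theta(w)<1/2$, then the restriction of $\max(0,2\theta-1)$ to $C_w$ is a $k$-separator. So we may take $\{a\in C_u:\theta(a)<1/2\}$ with the finitely many exits satisfying $e(w)\le k$ removed.

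*Step 2: new functions.* Define $\psi$ on $X$ as follows.

- On $N\cup(X\setminus C_t)$, put $\psi=0$.
- On $C_w$ with $w\in E_1$, put $\psi=1$.
- On $C_w$ with $w\in E_{k+1}\setminus E_k$, let $\psi$ be a $k$-separator for $w$.

Let $\chi_k$ be the indicator of $\bigcup_{w\in E_k}C_w$. All these functions are monotone.

They also belong to $\mathcal A$. To see this, let $z$ be a node other than the finitely many initial segments of $t$. If $z\notin C_t$, the functions vanish on $C_z$. If $z\in N$, then $\ell(z)\ge j$, so they vanish on $N_{\ell(z)}(z)\subseteq N$. If $z$ is in the cone at an exit, then $L_z(\psi)\le e(z)$ and $L_z(\chi_k)=0$.

Let $\tau'$ be the topology generated by $\Phi\cup\{\psi\}\cup\{\chi_k:k\ge1\}$. We verify (D) and (F) for $\tau'$.

The topologies $\tau$ and $\tau'$ agree on the open set $X\setminus C_t$ and on the cone at each exit. So it suffices to consider a node $u\in N$ and a neighborhood
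$$O'=O\cap\{\psi<1/m\}\cap\{\chi_m=0\},$$
where $O$ is a basic $\tau$-neighborhood of $u$.

*Step 3: property (D).* Let $\theta_0$ witness (D) in $\tau$ for $u$, $O$ and $\varepsilon$. Choose $k\ge m$ with $m/k\le\varepsilon$. On $C_u$, put
$$\theta=\max(\theta_0,\ \min(1,m\psi),\ \chi_k).$$
Then $\theta(u)=0$ and $\theta=1$ on $C_u\setminus O'$.

Let $z>u$ be a node. If $z\in N$, then $\theta=\theta_0$ on $N_{\ell(z)}(z)$. If $z$ is in the cone at an exit in $E_k$, then $\theta=1$ on $C_z$. In the remaining case, $L_z(\chi_k)=0$ and $L_z(\min(1,m\psi))\le me(z)/k$. In all cases $L_z(\theta)\le\varepsilon e(z)$.

*Step 4: property (F).* Fix a level $i$. Suppose first that $i\ge j$, and take $v\in N_i(u)$ that is $i$-good for $O$. Its level-$i$ children lie in $N$, where the new functions vanish. So $v$ is $i$-good for $O'$.

Now suppose $i<j$. By $(*)$, choose a node $u'\in O\cap N\setminus\overline U$. Since $O\subseteq C_u$, we have $u'\in N_j(u)$. By Step 1, $u'$ has a basic $\tau$-neighborhood $O_1\subseteq O$ missing $E_m$.

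By (F) for $\tau$, the set $O_1$ contains a level-$i$ child $z$ of a node of $N_i(u')$. Since $i<j$, we have $z\notin N$. Hence there is an exit $w$ with $u'<w\le z$. This exit lies in $O_1\cap N_i(u)$. In particular $w\notin E_m$, so $\psi(w)=\chi_m(w)=0$ and $w\in O'$.

Now $O'\cap C_w$ is a $\tau$-neighborhood of $w$. By (F) for $\tau$, some node of $N_i(w)\subseteq N_i(u)$ is $i$-good for $O'$.

*Conclusion.* By maximality, $\psi\in\Phi$. But $\psi(t)=0$ and $\psi=1$ on $U\cap C_t$. This contradicts $t\in\overline U$. ∎

### 2.4. Failure of closure preservation

**Proposition 2.4.** Let $A_0\subseteq\Lambda$ be uncountable. For each $x\in A_0$, let $U_x\subseteq X$ be a nonempty open set with $\sup_{U_x}\varphi_x<1$. Then $\{U_x:x\in A_0\}$ is not CP.

*Proof.* Write $B_x=\overline{U_x}$. A *position of depth $j$* is a triple $(t,W,A)$, where $t$ is a node, $W$ is an open neighborhood of $t$, and $A\subseteq A_0$ is uncountable, such that every $x\in A$ satisfies
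$$
t\in B_x,\qquad s(x):=\sup\{f_v(x):v\in T\cap N_j(t)\cap W\cap B_x\}<h_{t,j}(x). \tag{4}
$$
The set $T$ is countable and dense, so some node belongs to $U_x$ for uncountably many $x$. Since $h_{t,0}=1$, there is a position of depth $0$ with $W=X$.

**Claim.** Let $(t,W,A)$ be a position of depth $j$, and let $K\subseteq2^\omega$ be clopen with $A\cap K$ uncountable. Then there are $y\in A$ and a position $(t',W',A')$ of depth $j+1$ such that
$$
t<t'\in N_j(t),\quad A'\subseteq A\cap K,\quad \overline{W'}\subseteq W\setminus B_y,\quad h_{t',j+1}=f_{t'}\text{ off }K. \tag{5}
$$

*Proof of the claim.* For $x\in A\cap K$, choose a node $u\in N_j(t)\cap W\cap B_x$ with $f_u(x)>s(x)-2^{-j-1}$. Choose an open $W_0\ni u$ with $\overline{W_0}\subseteq W$. Then
$$u\in\overline{U_x\cap W_0}\subseteq B_x\cap W.$$
Lemma 2.3 gives a node $v\in N_j(u)$ that is $j$-good for $B_x\cap W$. Some level-$j$ child of $v$ lies in $B_x\cap W$, so $f_v(x)\le s(x)$. Thus we can choose a rational $q$ with
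$$
s(x)-2^{-j-1}<f_v(x)\le s(x)<q<h_{t,j}(x). \tag{6}
$$
The same pair $(v,q)$ is chosen for all $x$ in some uncountable set $A_1\subseteq A\cap K$.

Choose pairwise disjoint clopen sets $K_m\subseteq\{h_{t,j}>q\}$, $m\in\omega$, each meeting $A_1$. Since $h_{v,j}=h_{t,j}$, the words
$$v_m=v^\frown\bigl(j,\ \max(f_v,\,q1_{K_m}),\ K\bigr)$$
are nodes. They are distinct by (6), and they form a $j$-fan at $v$.

For each $x\in A_1$, almost all $v_m$ lie in $B_x\cap W$. So we can fix $m$ such that
$$A'=\{x\in A_1:v_m\in B_x\cap W\}$$
is uncountable. Put $t'=v_m$, and choose $y\in A_1\cap K_m$. We have $t'\in N_j(t)\cap W$ and $f_{t'}(y)=q>s(y)$. Therefore $t'\notin B_y$. Choose an open $W'\ni t'$ with $\overline{W'}\subseteq W\setminus B_y$.

By definition,
$$h_{t',j+1}=\min(h_{t,j},\ f_{t'}+2^{-j-1}1_K).$$
This equals $f_{t'}$ off $K$. For $x\in A'$, (6) gives $h_{t',j+1}(x)>s(x)$, while the supremum in (4) for the new triple is at most $s(x)$. This proves the claim.

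We now construct, for $\sigma\in2^{<\omega}$, positions $(t_\sigma,W_\sigma,A_\sigma)$ of depth $|\sigma|$ and clopen sets $K_\sigma\supseteq A_\sigma$. Start with a position of depth $0$ and $K_\emptyset=2^\omega$. At stage $\sigma$, choose disjoint clopen sets $K_{\sigma0},K_{\sigma1}\subseteq K_\sigma$ of diameter at most $2^{-|\sigma|}$, each meeting $A_\sigma$ in an uncountable set. Apply the claim to each of them.

For $\alpha\in2^\omega$, let $z_\alpha$ be the unique point of $\bigcap_jK_{\alpha|j}$. These points form a Cantor set, so we can fix $\alpha$ with $z_\alpha\notin\Lambda$. Write $t_j=t_{\alpha|j}$ and $W_j=W_{\alpha|j}$. Let $y_j$ be the point supplied by the claim in passing from $\alpha|j$ to $\alpha|(j+1)$.

We check that $a=\bigcup_jt_j$ is a branch. Its letters after $t_j$ have level at least $j$, so the levels tend to infinity. If $x\in\Lambda$, then $x\notin K_{\alpha|j}$ for some $j\ge1$. By (5), $h_{t_j,j}(x)=f_{t_j}(x)$. By (1), the floors along $a$ are then constant at $x$ from $t_j$ onward. Hence $a\in X$.

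Since $t_j\to a$ and $t_j\in B_{y_j}$, we have $a\in\overline{\bigcup_jU_{y_j}}$. On the other hand, $a\in\overline{W_{j+1}}$ for every $j$, and so $a\notin\overline{U_{y_j}}$ for every $j$. Thus the family is not CP. ∎

*Proof of Theorem A.* By Lemma 2.1, only the assertion about local $\pi$-bases remains. Suppose $\bigcup_n\mathcal U_n$ is a local $\pi$-base at $a\in X$, with each $\mathcal U_n$ CP. For each $x\in\Lambda$, choose a member $U_x$ contained in the neighborhood
$$\{\varphi_x<(1+\varphi_x(a))/2\}$$
of $a$. For some $n$, uncountably many $x$ satisfy $U_x\in\mathcal U_n$. This contradicts Proposition 2.4. ∎

## 3. Proofs of Theorems B and C(1)

We use the following standard facts (see [8, §5]). Stratifiability is hereditary. A stratifiable space is paracompact and has a $\sigma$-discrete network of closed sets.

Fix a stratifiable space $S$. By the Gruenhage–Junnila theorem, it has a quasi-base $\bigcup_{k\ge1}\mathcal C_k$ of closed sets, with each $\mathcal C_k$ CP. The next two lemmas are a uniform version of Ceder's construction [2] of CP neighborhood systems for closed sets.

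**Lemma 3.1.** For every CP family $\mathcal B$ of closed subsets of $S$, there are open sets $R(k,B)\supseteq B$, for $k\ge1$ and $B\in\mathcal B$, with the following properties.

(a) For each $k$, every point has a neighborhood on which the sets $R(k,B)$ have only finitely many different traces.

(b) If $\mathcal B'\subseteq\mathcal B$ and $x\notin\bigcup\mathcal B'$, then there are $k_0$ and a neighborhood of $x$ that misses $R(k,B)$ for all $k\ge k_0$ and $B\in\mathcal B'$.

*Proof.* Let $\bigcup_k\mathcal F_k$ be a closed network, where the families $\mathcal F_k$ are discrete and have no members in common. By collectionwise normality, choose open sets $W_F\supseteq F$ such that each family $\{W_F:F\in\mathcal F_k\}$ is discrete and $\overline{W_F}$ misses the closed set $\bigcup\{B\in\mathcal B:B\cap F=\emptyset\}$. Put
$$R(k,B)=S\setminus\bigcup\{\overline{W_F}:F\in\mathcal F_1\cup\dots\cup\mathcal F_k,\ F\cap B=\emptyset\}.$$
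Local finiteness gives openness and (a). For (b), choose $k_0$ and $F\in\mathcal F_{k_0}$ with $x\in F\subseteq S\setminus\bigcup\mathcal B'$, and use the neighborhood $W_F$. ∎

**Lemma 3.2.** For every CP family $\mathcal B$ of closed subsets of $S$, there is a CP family $\mathcal B^+$ of closed sets that contains a neighborhood base for each member of $\mathcal B$.

*Proof.* For $B\in\mathcal B$ and open $U\supseteq B$, put
$$B[U]=\bigcup_k\bigcup\{C\cap\overline{R(k,B)}:C\in\mathcal C_k,\ C\subseteq U\}.$$
Then $B\subseteq\operatorname{int}B[U]\subseteq B[U]\subseteq U$. Let $\mathcal B^+$ consist of these sets. It suffices to show that every union $\bigcup_iB_i[U_i]$ is closed.

Let $x$ lie outside this union. By (b), some neighborhood of $x$ misses all the terms $C\cap\overline{R(k,B_i)}$ with $k$ at least some $k_0$. Fix $k<k_0$. The terms with $x\notin C$ miss a common neighborhood of $x$, because $\mathcal C_k$ is CP. The other terms have $x\notin\overline{R(k,B_i)}$, and they miss a common neighborhood of $x$ by (a). ∎

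**Proposition 3.3.** Let $Y$ be a space with a base $\bigcup_{s\in\omega}\mathcal V_s$ and continuous functions $\eta_n:Y\to[0,\infty)$, $n\geq1$. Put $H_n=\{\eta_n=0\}$ and $Y(n,k)=\{\eta_n>1/k\}$. Assume:

**(Y1)** The sets $H_n$ are nowhere dense and cover $Y$.

**(Y2)** For each $s$ and each finite intersection $Q$ of sets $Y(n,k)$, including $Q=Y$, the family $\{V\cap Q:V\in\mathcal V_s\}$ is CP.

Then $S\times Y$ is $M_1$.

*Proof.* Fix $r$ and $s$. Put $\mathcal B_1=\mathcal C_r$ and $\mathcal B_{n+1}=\mathcal B_n^+$. Let $R_n$ be given by Lemma 3.1 for $\mathcal B_n$.

Given $V\in\mathcal V_s$ and a sequence $B_n\in\mathcal B_n$ with $B_n\subseteq\operatorname{int}B_{n+1}$, define
$$
\Sigma_n=\bigcap_{k\geq1}\bigl[(R_n(k,B_n)\times Y)\cup(S\times Y(n,k))\bigr],\qquad J=(S\times V)\cap\bigcap_n\Sigma_n.
$$
Let $\mathcal J_{r,s}$ be the family of interiors of all such sets $J$.

On $S\times Y(n,k_0)$, only the conditions with $k<k_0$ in the definition of $\Sigma_n$ matter. Hence $\Sigma_n\cap(S\times(Y\setminus H_n))$ is open. Also $B_n\times Y\subseteq\Sigma_n$, and Lemma 3.1(b) gives $\Sigma_n\cap(S\times H_n)=B_n\times H_n$. By (Y1),
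$$B_1\times V\subseteq J\subseteq\Bigl(\bigcup_nB_n\Bigr)\times V.$$

Given an open $U\subseteq S$ and $x\in U$, we can choose $r$ and $B_1\in\mathcal C_r$ with $x\in\operatorname{int}B_1\subseteq B_1\subseteq U$. By Lemma 3.2, we can then choose all the $B_n$ inside $U$. It follows that $\bigcup_{r,s}\mathcal J_{r,s}$ is a base of $S\times Y$.

We show that $\mathcal J_{r,s}$ is CP. Let $J_i$, $i\in I$, be sets as above, with data $V_i$, $B_{n,i}$, $\Sigma_{n,i}$. Suppose
$$(x,y)\in\overline{\bigcup_{i\in I}J_i}. \tag{7}$$
It suffices to find $i$ with $(x,y)\in\overline{\operatorname{int}J_i}$. Let $m$ be least with $y\in H_m$.

*First reduction.* By Lemma 3.1(b), there are $k$ and a neighborhood $W_0$ of $x$ that misses $R_m(k,B_{m,i})$ whenever $x\notin B_{m,i}$. The neighborhood $W_0\times\{\eta_m<1/k\}$ of $(x,y)$ misses all the corresponding $J_i$. Discarding these indices, we may assume that $x\in B_{m,i}$ for every $i\in I$.

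*Second reduction.* Choose $k_0$ with $y\in Y_0:=\bigcap_{n<m}Y(n,k_0)$. By Lemma 3.1(a), there is an open $W\ni x$ on which the sets $R_n(k,B_{n,i})$, for $n<m$ and $k<k_0$, have finitely many traces. Partition $I$ into finitely many classes according to these traces, and keep one class for which (7) holds. Now
$$\Gamma=(W\times Y_0)\cap\bigcap_{n<m}\Sigma_{n,i}$$
does not depend on $i$. It is a finite union of rectangles $O\times Q$, where $O$ is open and $Q$ is as in (Y2).

*Choice of the index.* By (7), one of these rectangles satisfies
$$(x,y)\in\overline{O\times\bigcup_i(Q\cap V_i)}.$$
Thus $x\in\overline O$, and (Y2) gives $i$ with $y\in\overline{Q\cap V_i}$. The set
$$D=\Sigma_{m,i}\cap\bigl(\operatorname{int}B_{m+1,i}\times(V_i\setminus H_m)\bigr)$$
is open and is contained in $\Sigma_{n,i}$ for all $n\ge m$. Consequently $D\cap(O\times Q)\subseteq\operatorname{int}J_i$.

Let $y'\in(Q\cap V_i)\setminus H_m$. Since $x\in B_{m,i}$, the point $(x,y')$ lies in $D\cap\overline{O\times Q}$, and hence in $\overline{\operatorname{int}J_i}$. As $H_m$ is nowhere dense, $y$ is in the closure of the set of such $y'$. Therefore $(x,y)\in\overline{\operatorname{int}J_i}$. ∎

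*Proof of Theorem B.* For $Y=\mathbb Q=\{q_n:n\geq1\}$, take $\eta_n(y)=|y-q_n|$ and split a countable base into one-element families.

Now let $Y=C_k(M)$. The sets
$$K_\kappa=\{\infty\}\cup\{(i,k):k<\kappa(i)\},\qquad\kappa\in\omega^\omega,$$
are compact, and every compact subset of $M$ lies in one of them. We use the following property of the fan, as in [11].

$(\dagger)$ For each compact $K$ and each $n$, there is an isolated point in $M_n\setminus K$. The value of a continuous function at that point can be changed arbitrarily without affecting continuity.

Define
$$\eta_n(f)=\sum_{i\ge n}\sum_{k\in\omega}2^{-i-k}\arctan\max\bigl(0,\ |f(i,k)-f(\infty)|-1\bigr).$$
The series converges uniformly, so $\eta_n$ is continuous. Its zero set is
$$H_n=\{f:|f-f(\infty)|\le1\text{ on }M_n\}.$$
These closed sets cover $Y$ by continuity at $\infty$, and they have empty interior by $(\dagger)$. This proves (Y1).

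Consider the open sets
$$V_\kappa=\{f:|f(\infty)|<1,\ |f|<2\text{ on }K_\kappa\}.$$
The closure of $V_\kappa$ is defined by the corresponding weak inequalities. We show that these sets form a CP family.

Suppose $f\notin\overline{V_\kappa}$ for all $\kappa$ in a set $I$. If $|f(\infty)|>1$, then $\{g:|g(\infty)|>1\}$ is a neighborhood of $f$ missing all $V_\kappa$. Otherwise, only finitely many columns $\{i\}\times\omega$ contain a point where $|f|>2$. Let $F$ consist of the first such point in each of these columns. Every $K_\kappa$ with $\kappa\in I$ meets $F$. So $\{g:|g|>2\text{ on }F\}$ is a neighborhood of $f$ missing all $V_\kappa$ with $\kappa\in I$.

The rational-valued functions that are constant off a finite set of isolated points form a countable dense subset of $Y$. Let $d$ range over this set and $l$ over $\omega$. The countably many CP families $\{d+2^{-l}V_\kappa:\kappa\in\omega^\omega\}$ together form a base. Take these as the families $\mathcal V_s$.

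To check (Y2), let $Q=\bigcap_{p\le m}Y(n_p,k_p)$, and let $f\in\overline{\bigcup_i(V_i\cap Q)}$ with all $V_i\in\mathcal V_s$. Then $f\in\overline{V_i}$ for some $i$, and $\eta_{n_p}(f)\ge1/k_p$ for all $p$.

Let $O$ be an open neighborhood of $f$. There is a compact $K$ such that every continuous function agreeing with $f$ on $K$ lies in $O\cap\overline{V_i}$. By $(\dagger)$, we can change $f$ at one point outside $K$ so that all the $\eta_{n_p}$ strictly increase. The new function lies in $O\cap Q\cap\overline{V_i}$. Since $O\cap Q$ is open, it meets $V_i$. Thus $f\in\overline{V_i\cap Q}$.

Proposition 3.3 now applies. ∎

We need the Dugundji extension theorem in the form given by Michael [16, Theorem 7.1] and used in [11]: *if $F$ is closed in a metrizable space $Z$, then restriction $C_k(Z)\to C_k(F)$ has a continuous linear right inverse.*

*Proof of Theorem C(1).* Suppose first that $Z$ is locally compact. Then $Z$ is a topological sum of nonempty locally compact $\sigma$-compact spaces, so $C_k(Z)$ is a product of nontrivial metrizable spaces. Points of a stratifiable space are $G_\delta$, so there are only countably many factors. Hence $C_k(Z)$ is metrizable, and therefore $M_1$.

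Otherwise, $Z$ contains a closed copy of $M$ [4, Lemma 8.3]. Let $\rho:C_k(Z)\to C_k(M)$ be restriction, and let $E$ be a continuous linear right inverse. The map
$$f\mapsto(f-E\rho f,\ \rho f)$$
is a homeomorphism of $C_k(Z)$ onto $\ker\rho\times C_k(M)$. The subspace $\ker\rho$ is stratifiable, so Theorem B applies.

The statement for Polish $Z$ follows because $C_k(Z)$ is then stratifiable [6]. ∎

## 4. Proof of Theorem C(2)

The $\sigma$-compact case is the theorem of [10]. A Polish space $Z$ that is not $\sigma$-compact contains a closed copy of $P=\omega^\omega$, by Hurewicz's theorem [14, Theorem 7.10]. The extension operator then embeds $C_k(P)$ in $C_k(Z)$. So it suffices to show that $C_k(P)$ is not a $\mu$-space.

For $\sigma\in\omega^{<\omega}$, let $[\sigma]\subseteq P$ be the corresponding basic clopen set. Let $D$ be the countable set of nonnegative functions that are finite rational linear combinations of the $1_{[\sigma]}$. It is closed under $\max$ and $\min$. For $f\le h$ in $D$, write $[f,h]=\{g\in D:f\le g\le h\}$.

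Suppose $C_k(P)$ embeds in a countable product of $F_\sigma$-metrizable spaces. For each $x\in P$, the set $\{f:f(x)<1/2\}$ contains an open neighborhood $U_x$ of $0$ determined by finitely many factors. By the Baire category theorem, one finite subproduct $Y$ serves for all $x$ in a nonmeager set $A_0$.

Let $\pi:C_k(P)\to Y$ be the projection. Write $Y=\bigcup_{k\in\omega}Y_k$, with each $Y_k$ closed and metrizable. The closed sets $F_k=\pi^{-1}(Y_k)$ cover $C_k(P)$. Since $Y_k$ is first countable, each $g\in F_k$ has open neighborhoods $O(k,g,i)$, $i\in\omega$, such that
$$
x\in A_0\text{ and }g\in U_x\quad\Longrightarrow\quad O(k,g,i)\cap F_k\subseteq U_x\text{ for some }i. \tag{8}
$$

In this section, a *position* is a tuple $(f,h,W,A)$, where $f\le h$ belong to $D$, $W$ is an open neighborhood of $f$, and $A\subseteq A_0$ is nonmeager, such that every $x\in A$ satisfies
$$f\in U_x,\qquad s(x):=\sup\{g(x):g\in[f,h]\cap W\cap U_x\}<h(x).$$
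For example, $(0,1,C_k(P),A_0)$ is a position.

**Claim.** For every position $(f,h,W,A)$ and every $k$, there is a position $(f',h',W',A')$ with
$$f\le f'\le h'\le h,\qquad h'\le f'+2^{-k},\qquad\overline{W'}\subseteq W\setminus F_k.$$

*Proof of the claim.* For $x\in A$, consider the nonempty set
$$G_x=\{g\in[f,h]\cap W\cap U_x:g(x)>s(x)-2^{-k}\}.$$
We first show that $\{x\in A:G_x\subseteq F_k\}$ is meager.

Suppose not. By (8) and the countability of $D$, there are a nonmeager set $A_1\subseteq A$, a function $g\in D$, an open $O\ni g$ and a rational $q$ such that every $x\in A_1$ satisfies
$$g\in G_x\subseteq F_k,\qquad O\cap F_k\subseteq U_x,\qquad s(x)<q<h(x).$$
Choose $\sigma$ with $[\sigma]\subseteq\overline{A_1}$. The set $\{h>q\}$ is clopen, so it contains $[\sigma]$. Hence the functions
$$g_m=\max(g,\,q1_{[\sigma^\frown m]})$$
belong to $[f,h]$. They converge to $g$, because each compact set meets only finitely many of the sets $[\sigma^\frown m]$.

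Fix $x_0\in A_1$, and choose $m$ with $g_m\in O\cap W\cap U_{x_0}$. Since $g_m\ge g$, we have $g_m\in G_{x_0}\subseteq F_k$. Now choose $y\in A_1\cap[\sigma^\frown m]$. Then $g_m\in O\cap F_k\subseteq U_y$, yet $g_m(y)\ge q>s(y)$. This contradicts the definition of $s(y)$.

So $G_x\setminus F_k\ne\emptyset$ for a nonmeager set of $x\in A$. Since $D$ is countable, a single function $f'$ belongs to $G_x\setminus F_k$ for all $x$ in a nonmeager set $A'\subseteq A$. Put $h'=\min(h,f'+2^{-k})$, and choose an open $W'\ni f'$ with $\overline{W'}\subseteq W\setminus F_k$. For $x\in A'$, the new supremum is at most $s(x)$, and $s(x)<h'(x)$. This proves the claim.

Apply the claim successively for $k=0,1,\dots$, obtaining positions $(f_k,h_k,W_k,A_k)$. The functions $f_k$ converge uniformly to some $f_\infty\in C_k(P)$. For every $k$ we have $f_\infty\in\overline{W_{k+1}}$, and hence $f_\infty\notin F_k$. This is impossible, since the sets $F_k$ cover $C_k(P)$. ∎
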